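\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\newtheorem{defi}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{exam}[equation]{Example}
\def\A{{\mathbf A}}\def\C{{\mathbf C}}\def\N{{\mathbf N}}
\def\P{{\mathbf P}}\def\Q{{\mathbf Q}}\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}\def\F{{\mathbf F}}
\def\ga{{\mathbf G}_a}\def\Aff{{\mathbb A}}
\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}
\def\bs{{\mathbf s}}\def\bj{{\mathbf j}}\def\one{{\mathbf 1}}
\def\fin{{\mathrm{fin}}}
\let\eps\varepsilon\let\phi\varphi
\def\norm#1{\left\|{#1}\right\|}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\vol}{vol}

\title[Triangular compactifications of affine space]
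{Points of bounded height\\ on triangular compactifications\\ of affine space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We extend the theorem of Chambert-Loir and Tschinkel on vector groups to
compactifications of affine space which carry additive actions only formally,
along the strata of the boundary. We obtain asymptotic formulas with a power
saving for all big line bundles over all number fields. In each dimension, the
result applies to varieties whose automorphism group is one-dimensional.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

Schanuel~\cite{Sch} counted the points of bounded height in projective space
over a number field~$F$. The conjectures of Batyrev and Manin~\cite{BM} and of
Peyre~\cite{P} predict similar formulas for other varieties, in terms of the
effective cone and of a Tamagawa measure. For compactifications of affine
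space, the most general results come from group actions:
\begin{itemize}
\item Chambert-Loir and Tschinkel~\cite{CLT} treated equivariant
compactifications of~$\ga^n$, for every big line bundle and with a power saving;
\item Shalika and Tschinkel~\cite{ST} treated the anticanonical height on
two-sided compactifications of unipotent groups;
\item Takloo-Bighash, Tanimoto and Tschinkel~\cite{TTT} recently obtained the
leading term for one-sided compactifications of solvable and of semisimple
groups, and for certain spherical homogeneous spaces. For unipotent groups they
also study other big line bundles.
\end{itemize}

All these theorems require a group acting with a dense orbit. We show that the
full theorem of~\cite{CLT} holds under a hypothesis which is local along the
boundary and does not produce such a group.

By a \emph{compactification} we mean an integral projective $F$-variety $X$
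containing $\Aff^n=\Spec F[x_1,\dots,x_n]$ as a dense open subset. We write $D$
for the reduced boundary. One compactification \emph{dominates} another if the
identity of $\Aff^n$ extends to a morphism from the first to the second.

\begin{defi}\label{defi}
A compactification $X$ is \emph{triangular} if there is a chain of closed
subsets $D=D^1\supset\dots\supset D^{l+1}=\emptyset$ with the following
property. For each stratum $W=D^k\setminus D^{k+1}$, the formal completion
$\hat X_W$ carries $n$ actions $T_1,\dots,T_n$ of $\ga$, defined over~$F$, which
preserve $D$ and satisfy
\[ x_j\circ T_i(g)=x_j+\delta_{ij}\,g\qquad\text{for } j\le i. \]
\end{defi}

Nothing is asked for $j>i$. The actions need not commute, and those attached to
different strata are unrelated. Equivariant compactifications of $\ga^n$ are
triangular, as are all projective varieties with a dense orbit of a unipotent
group. Section~\ref{sec.geometry} constructs many others. They come from
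suitable twists of arbitrary vector bundles, and from towers of fibrations whose
fibres degenerate at infinity.

Let $X$ be smooth and dominated by a triangular compactification. The
$F$-irreducible components $D_\alpha$ ($\alpha\in\cA$) of $D$ form a basis of
$\Pic(X)$ and generate the effective cone, and $-K_X=\sum\rho_\alpha D_\alpha$
with $\rho_\alpha\ge1$ (Section~\ref{sec.vector}). A class
$\lambda=\sum\lambda_\alpha D_\alpha$ is thus big when all $\lambda_\alpha>0$.
We then put
\[ a=\max_\alpha\rho_\alpha/\lambda_\alpha,\qquad
\cB=\{\alpha\,;\,\rho_\alpha=a\lambda_\alpha\},\qquad b=\#\cB. \]
Equip the line bundle of class $\lambda$ with an adelic metric which is
Lipschitz at the archimedean places, locally constant at the others, and given
by a model almost everywhere. Let $H_\lambda$ be the height, and let
$N(\lambda,B)$ be the number of $x\in F^n$ with $H_\lambda(x)\le B$.

\begin{theo}\label{theo.main}
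Let $X$ be a smooth compactification which is triangular, or dominated by a
triangular one, and let $\lambda$ be big.

\textup{a)} The series $Z_\lambda(s)=\sum_{x\in F^n}H_\lambda(x)^{-s}$ converges
for $\Re(s)>a$. For some $\delta>0$ it extends meromorphically to
$\Re(s)>a-\delta$, with polynomial growth in vertical strips. Its only pole
there is at $s=a$ and has order exactly~$b$.

\textup{b)} Put $c_\lambda=\lim_{s\to a}(s-a)^bZ_\lambda(s)>0$. There are
$\delta'>0$ and a polynomial $P$ of degree $b-1$, with leading coefficient
$c_\lambda/(a\,(b-1)!)$, such that
\[ N(\lambda,B)=B^aP(\log B)+O(B^{a-\delta'}). \]

\textup{c)} Suppose that $a\lambda-\rho$ is rigid, that is, every nonconstant
polynomial has a pole along some $D_\alpha$ with $\alpha\in\cB$. Then
\[ c_\lambda=\lim_{s\to a}(s-a)^b\int_{\A_F^n}H_\lambda(x)^{-s}\,dx, \]
where $dx$ gives $F^n$ covolume one. In particular
$c_\rho=\tau(\mathcal K_X)\prod_\alpha\rho_\alpha^{-1}$, where
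$\tau(\mathcal K_X)$ is Peyre's Tamagawa number.
\end{theo}

This contains Theorem~0.1 of~\cite{CLT}. Here is a concrete new case, in which
$H$ denotes the usual height on $\P^1(F)$.

\begin{coro}\label{coro}
Let $g_{ij}\in F[w]$ \textup{($2\le i\le n$)} be any finite family of
polynomials. The number of $x\in F^n$ such that
\[ \prod_iH(x_i)\prod_{i,j}H\big(x_i-g_{ij}(x_{i-1})\big)\le B \]
is $B^aP(\log B)+O(B^{a-\delta'})$, for some $a,\delta'>0$ and a nonzero
polynomial~$P$. If $n\ge2$ and $w^3-w$ occurs for each~$i$, then every smooth
triangular compactification on which these functions extend to morphisms to
$\P^1$ has a one-dimensional automorphism group.
\end{coro}

One would like to replace Definition~\ref{defi} by its infinitesimal form:
\begin{itemize}
\item[(T)] \emph{near every point of $X$ there are regular vector fields
$\theta_1,\dots,\theta_n$, tangent to~$D$, with $\theta_i(x_j)=\delta_{ij}$ for
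$j\le i$.}
\end{itemize}
Equivariance under $\ga^n$ amounts to these equations for all $i$ and~$j$. We do
not prove Theorem~\ref{theo.main} under (T) alone when $n\ge3$. We do obtain the
order of magnitude, and we show that a hypothesis in codimension one is not
enough.

\begin{theo}\label{theo.inf}
Consider smooth compactifications whose boundary has geometrically strict normal
crossings.

\textup{a)} If $n=2$ and \textup{(T)} holds, the conclusions of
Theorem~\ref{theo.main} hold.

\textup{b)} For all $n$, \textup{(T)} implies
$N(\lambda,B)\asymp B^a(\log B)^{b-1}$ for every big~$\lambda$.

\textup{c)} There is a threefold over $\Q$ which has actions as in
Definition~\ref{defi} along a dense open subset of each~$D_\alpha$, and a big
class on it with $a=3$ and $N(\lambda,B)\gg B^4$.
\end{theo}

Let us outline the proof of Theorem~\ref{theo.main}.

The height is not periodic, so the Poisson formula of~\cite{CLT} does not reduce
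to a sum over a lattice. We use the formal actions to write the $p$-adic height,
up to a small remainder, as an average of indicator functions of \emph{cells}
$\phi(\Z_p^n)$. Here $\phi$ is a triangular polynomial automorphism of bounded
degree. These automorphisms form a unipotent group~$G$ which in general does not
act on~$X$. Nevertheless, the weighted number of rational points in a product of
cells is a function on a nilmanifold attached to~$G$.

Rescaling the normal coordinate of a boundary divisor moves the cells along a
polynomial orbit, to which we apply the theorem of Green and Tao~\cite{GT}. Each
set $I$ of divisors gives equidistribution under a subgroup $G_I\subset G$.
Inclusion and exclusion over $I$ then yields the meromorphic continuation.

From~\cite{CLT} we take the zeta function in several variables, the use of
Denef's formula~\cite{D}, and the identification of Peyre's constant. Isolating
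transverse contacts, and reducing equidistribution to additive characters, are
also steps in the proof of~\cite{TTT}, where the group acts on~$X$.

\section{Geometry}\label{sec.geometry}

We abbreviate ``geometrically strict normal crossings'' to snc. When $X$ is
smooth, the actions $T_i$ preserve each $D_\alpha$, because a derivation
preserving a reduced divisor preserves its components.

\begin{prop}\label{prop.res}
Every triangular compactification is dominated by a smooth triangular one with
snc boundary.
\end{prop}
\begin{proof}
Temkin~\cite[\S1.1]{T} attaches to $(X,D)$ a sequence of blow-ups $X'\to X$ with
centres over~$D$, such that $X'$ is smooth with snc boundary. The construction
applies to quasi-excellent schemes and formal schemes of characteristic zero,
and commutes with regular morphisms.

The projection and the action $T_i$ give two regular morphisms
$\ga\times\hat X_W\to X$, under which $D$ has the same inverse image. Hence the
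two pull-backs of the sequence coincide. So $T_i$ lifts, uniquely, to the
completion of $X'$ along the inverse image of~$W$.
\end{proof}

\begin{prop}
If a unipotent group $U$ acts on a projective variety $X$ with a dense
orbit~$O$, then $X$ is triangular for suitable coordinates on~$O$.
\end{prop}
\begin{proof}
Choose a central series $U=U_0\supset U_1\supset\cdots$ with quotients~$\ga$.
Each map $U_k\backslash O\to U_{k-1}\backslash O$ is either an isomorphism or a
torsor under $U_{k-1}/U_k$. These torsors are trivial, their bases being affine
by induction. Let $x_1,\dots,x_n$ be their fibre coordinates, and let $T_i$ be a
one-parameter subgroup lifting the group of the $i$-th torsor. The single
stratum $W=D$ suffices.
\end{proof}

Call \emph{degeneration} a smooth compactification $V$ of $\Aff^1\times\Aff^k$,
with coordinates $(w,z)$ and snc boundary, such that:
\begin{itemize}
\item $w$ extends to a morphism $V\to\P^1$;
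\item the translations of $z$ extend to an action of $\ga^k$ on~$V$;
\item $w^{-1}(\Aff^1)=\Aff^1\times V_0$ for a compactification $V_0$
of~$\Aff^k$.
\end{itemize}
The fibre $V_\infty$ may have any number of components, with any multiplicities.

\begin{prop}\label{prop.tower}
Let $Y$ be a smooth triangular compactification of~$\Aff^m$, and $f$ a
nonconstant polynomial extending to a morphism $Y\to\P^1$. For any degeneration
$V$, the variety $X=Y\times_{\P^1}V$ is triangular for the coordinates $(x,z)$.
In particular, $V$ is triangular.
\end{prop}
\begin{proof}
The scheme $X$ is flat over $Y$ with integral generic fibre, so it is integral.
For the last $k$ actions we take the translations of~$z$. The divisor
$f^*(\infty)$ is supported on the boundary of $Y$, so the given actions preserve
it. We may therefore assume that each stratum $W$ of $Y$ lies in $f^{-1}(\infty)$
or is disjoint from it. Away from $f^{-1}(\infty)$ the fibration is a product.
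There we use the strata $\Aff^m\times(V_0\setminus\Aff^k)$ and $W\times V_0$,
and let $T_1,\dots,T_m$ act on the first factor.

Stratify $V_\infty$ by $\ga^k$-stable affine subsets~$W'$. This is done by
noetherian induction, using invariant sections of ample line bundles. Put
$t_V=1/w$ and $t_Y=1/f$. Since $t_V$ is locally a unit times a nonconstant
monomial and $W'$ is affine, there is a vector field $\eta$ on $\hat V_{W'}$,
tangent to the boundary, with $\eta(t_V)=t_V$.

Let $W\subset f^{-1}(\infty)$, and write $t_Y\circ T_i(g)=u(g,y)\,t_Y$. The unit
$u$ is a cocycle. It equals $1$ on the reduced scheme $\ga\times W$, where units
do not depend on~$g$. So $\log u$ is topologically nilpotent, and
\[ g\cdot(y,v)=\big(T_i(g)y,\ \exp(\log u(g,y)\cdot\eta)\,v\big) \]
defines an action on the completion of $Y\times V$ along $W\times W'$. It
multiplies both $t_Y$ and $t_V$ by~$u$. Hence it preserves $X$ and its boundary,
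and it has the required effect on $x_1,\dots,x_i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro}, granted Theorem~\ref{theo.main}]
Map $\Aff^2$ to a product of projective lines by $w$, $z$ and the $z-g_{ij}(w)$,
for fixed~$i$. The closure of the image is stable under translation of~$z$, and
equals $\Aff^1\times\P^1$ over $w\ne\infty$. An equivariant resolution over
$w=\infty$ is a degeneration~$V_i$. Start with $Y_1=\P^1$, and let $Y_i$ be a
triangular resolution of $Y_{i-1}\times_{\P^1}V_i$, formed with $f=x_{i-1}$. The
given product is the height of a big line bundle on~$Y_n$, and
Theorem~\ref{theo.main} applies.

For the last assertion, let $\xi$ be a global vector field and $g=w^3-w$. The
functions $x=x_{i-1}$, $y=x_i$ and $y-g(x)$ define morphisms to $\P^1$ with
connected fibres, so $\xi$ descends along each of them. There are therefore
polynomials $Q_1,Q_2,Q_3$ with $\xi x=Q_1(x)$, $\xi y=Q_2(y)$ and
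\[ Q_2(y)-g'(x)Q_1(x)=Q_3(y-g(x)). \]
Applying $\partial_x\partial_y$ shows that $Q_3$ has degree at most one. If $c$
is its slope, then $g'Q_1-cg$ is constant. As $g$ has two distinct critical
values, we get $c=0$, then $Q_1=0$, and $Q_2$ is constant. Thus $\xi$ is a
multiple of $\partial/\partial x_n$. This field is regular, by
Lemma~\ref{lemm.T} below.
\end{proof}

\begin{exam}
Let $Y$ be a smooth equivariant compactification of~$\ga^m$. Let $E$ be a vector
bundle on $Y$, not assumed equivariant, having $k$ global sections which form a
basis over~$\Aff^m$. Then the projective completion of $E$ is triangular.

Indeed, each stable subvariety of $Y$ has a dense stable open subset
$W=W_0\times\Aff^j$, with $W_0$ affine and the fibres over $W_0$ as orbits. By
the Quillen--Suslin theorem, $E$ is trivial on $W$ after shrinking~$W_0$, and
hence trivial on $\hat Y_W$. Let $\ga^m$ act on the first factor of
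$\hat Y_W\times\P^k$, and use translation by the given sections for the last $k$
actions. Over $\Aff^m$, use the given basis.
\end{exam}

\begin{lemm}\label{lemm.weil}
If $X$ is smooth and triangular with snc boundary, so is its Weil restriction
to~$\Q$.
\end{lemm}
\begin{proof}
Over $\bar\Q$ the restriction is $\prod_\sigma X^\sigma$. Put $W_0=\Aff^n$, with
the translations, and let $W_1,W_2,\dots$ be the boundary strata. Group the
products $\prod_\sigma W_{k(\sigma)}^\sigma$ according to $\sum k(\sigma)$. This
gives strata defined over~$\Q$, in which each product is open and closed.

Write $x_i=\sum_le_lx_{il}$ in a basis $(e_l)$ of~$F$, and order the $x_{il}$
lexicographically. Let $T_{il}(g)$ act on the factor $\sigma$ by
$T_i^\sigma(\sigma(e_l)g)$. These actions descend to $\Q$ and satisfy the
definition.
\end{proof}

\section{Vector fields}\label{sec.vector}

\begin{lemm}\label{lemm.T}
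A smooth triangular compactification satisfies~\textup{(T)}.
\end{lemm}
\begin{proof}
Choose $C_0$ such that the $x_j$ are sections of $\mathcal M=\mathcal O(C_0D)$.
Condition (T) says that, for each $i$, the section $(0,\dots,0,1)$ lies in the
image of the map of coherent sheaves
\[ \mathcal T_X(-\log D)\to\mathcal M^{\oplus i},\qquad
\theta\mapsto(\theta x_j)_{j\le i}. \]
By faithful flatness this can be checked after completion. At the boundary, the
generator of $T_i$ is a preimage.
\end{proof}

\begin{lemm}\label{lemm.pic}
Let $X$ be smooth and satisfy \textup{(T)} at the generic points of~$D$. Then no
nonzero polynomial vanishes along a~$D_\alpha$. The $D_\alpha$ form a basis of
$\Pic(X)$ and generate the effective cone, and $\rho_\alpha\ge1$.
\end{lemm}
\begin{proof}
Suppose that $P\neq0$ vanishes along $D_\alpha$, and let $x_i$ be the last
variable occurring in~$P$. Then $\theta_iP=\partial P/\partial x_i$ is nonzero
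and also vanishes along~$D_\alpha$. Repeating this leads to a nonzero constant,
which is absurd. Hence the closure of any hypersurface of $\Aff^n$ is equivalent
to an effective boundary divisor. The $D_\alpha$ form a basis because $\Aff^n$
has trivial Picard group and only constant units. Finally,
$\theta_1\wedge\dots\wedge\theta_n$ is dual to $dx_1\wedge\dots\wedge dx_n$ and
vanishes along~$D_\alpha$.
\end{proof}

The hypothesis of this lemma passes to any smooth compactification dominated
by~$X$.

\begin{proof}[Proof of Theorem~\ref{theo.inf}\,\textup{a)}, granted
Theorem~\ref{theo.main}]
If $t$ is a local equation of the polar divisor of~$x_1$, the $\theta_i$
preserve the ideal $(t,tx_1)$. So they vanish at the base points of $x_1$, and
(T) persists when these are blown up. We may thus assume that $x_1$ is a
morphism. By Lemma~\ref{lemm.pic}, no boundary curve lies in a finite fibre.
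These fibres are therefore integral, and $X$ is $\Aff^1\times\P^1$
over~$\Aff^1$. The field $\theta_2=\partial/\partial x_2$ is global, so the
translations of $x_2$ extend. Thus $X$ is a degeneration, and
Proposition~\ref{prop.tower} applies.
\end{proof}

\section{Heights}

\emph{From now on, unless stated otherwise, $F=\Q$ and $X$ is smooth, has snc
boundary and satisfies \textup{(T)}.} The letters $C,c$ denote positive
constants which may change from line to line.

Fix adelic metrics, as in the introduction, on the $\mathcal O(D_\alpha)$. Let
$H_{\alpha,v}$ be the inverse of the norm of the canonical section. For
$\bs\in\C^\cA$ put $u_\alpha=s_\alpha-\rho_\alpha+1$,
$H_v(x;\bs)=\prod_\alpha H_{\alpha,v}(x)^{s_\alpha}$ and $H=\prod_vH_v$. Define
\[ Z(\bs)=\sum_{x\in\Q^n}H(x;\bs)^{-1},\qquad
\hat H(\bs)=\int_{\A_\Q^n}H(x;\bs)^{-1}\,dx. \]
Let $S$ be a finite set of places, containing $\infty$ and~$2$, outside which
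all our data have good models. We shall enlarge it finitely many times.

Embed $X$ in projective space by polynomials which include $1,x_1,\dots,x_n$.
Their maximum is comparable to a product of positive powers of the
$H_{\alpha,v}$. With $\langle x\rangle=\max(1,|x|_v)$, this gives
\begin{equation}\label{eq.size}
1\ll H_{\alpha,v}(x)\ll\langle x\rangle^C,\qquad
\langle x\rangle\ll\prod_\alpha H_{\alpha,v}(x)^C.
\end{equation}
It also shows that the inclusion $\Q_v^n\to X(\Q_v)$ has Lipschitz constant
$\ll R^C$ on the ball $\langle x\rangle\le R$. Outside $S$ the implied constants
are~$1$.

For $p\notin S$ and $m\in\N^\cA$, let
\[ \Sigma_m=\{x\in\Q_p^n\,;\,H_{\alpha,p}(x)=p^{m_\alpha}
\text{ for all }\alpha\}. \]
We write $|m|=\sum m_\alpha$, and $\Sigma_\alpha$ when $m$ is the basis vector
indexed by~$\alpha$. We have $\Sigma_0=\Z_p^n$. By the above, $\Sigma_m$ lies in
$p^{-C|m|}\Z_p^n$ and is stable under translation by $p^{C|m|}\Z_p^n$.

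Let $F_\alpha$ be the field of constants of $D_\alpha$, and $r_\alpha(p)$ the
number of its primes of norm~$p$. The measure $dx$ is $H_p(x;\rho)$ times the
canonical measure on $X(\Z_p)$. Integrating over residue discs, as in Denef's
formula \cite[\S\S9, 11]{CLT}, and using the Lang--Weil estimate, one gets
\begin{equation}\label{eq.vol}
\begin{aligned}
\vol\Sigma_m&\ll(1+|m|)^n\,p^{m\cdot\rho-|m|},\\
\vol\Sigma_\alpha&=p^{\rho_\alpha-1}\big(r_\alpha(p)+O(p^{-1/2})\big).
\end{aligned}
\end{equation}
These computations use only the normal crossings.

\section{Meromorphic continuation and asymptotics}

The following statement is proved in Sections \ref{sec.general}
to~\ref{sec.sum}.

\begin{prop}\label{prop.key}
Assume that $X$ is triangular.

\textup{a)} There are $\delta>0$ and holomorphic functions $\Phi_I$
\textup{($I\subset\cA$)} on the domain $\Re(u_\alpha)>1-\delta$, of polynomial
growth in vertical strips, with the following property. When all
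$\Re(u_\alpha)>1$, the series $Z(\bs)$ converges absolutely and
\[ Z(\bs)=\sum_{I\subset\cA}\Phi_I(\bs)
\prod_{\alpha\in I}\zeta_{F_\alpha}(u_\alpha). \]

\textup{b)} Suppose that every nonconstant polynomial has a pole along some
$D_\alpha$ with $\alpha$ in a given set~$\cB$. Then the terms with $I\supset\cB$
add up to $\hat H(\bs)$.

\textup{c)} For bounded real $u_\alpha>1$, one has
$Z(\bs)\gg\prod_\alpha\zeta_{F_\alpha}(u_\alpha)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{theo.main}]
Here $F$ and $X$ are as in the theorem. Let $\pi\colon X'\to X$ be given by
Proposition~\ref{prop.res}. Since $X$ is smooth, the divisor
\[ a\pi^*\lambda+K_{X'}=\pi^*(a\lambda-\rho)+K_{X'/X} \]
has a positive coefficient at every exceptional divisor. So $a$ and $\cB$ are
unchanged on~$X'$. Weil restriction changes neither the counting problem, nor
the adelic integral, nor the data $\rho_\alpha,\lambda_\alpha,F_\alpha$. It
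preserves rigidity, by the K\"unneth formula. By Lemma~\ref{lemm.weil} we may
thus apply Proposition~\ref{prop.key}, with metrics chosen so that
$Z_\lambda(s)=Z(s\lambda)$.

On this line, $u_\alpha=1+\lambda_\alpha(s-a)$ for $\alpha\in\cB$. The other
$u_\alpha$ have real part $>1$ in a half-plane $\Re(s)>a-\delta$. Parts a) and
c) of the proposition now give assertion~a). The Tauberian theorem for Dirichlet
series with positive coefficients and polynomial growth
\cite[Appendix~A]{CLT2} turns a) into~b).

Terms with $I\not\supset\cB$ have a pole of order less than $b$, so part b) of
the proposition gives the formula in~c). For $\lambda=\rho$, rigidity holds
because $X$ is projective. The limit is then
$\tau(\mathcal K_X)\prod\rho_\alpha^{-1}$ by the computation in
\cite[Prop.~6.2]{CLT}. That computation needs only \eqref{eq.vol} on~$X'$, the
boundary basis of the geometric Picard group, and the fact that
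$H_v(x;\rho)^{-1}dx$ is the local Tamagawa measure.
\end{proof}

\section{General estimates}\label{sec.general}

A map $\phi$ is \emph{unitriangular} if $\phi(g)_j=g_j+P_j(g_1,\dots,g_{j-1})$
for polynomials~$P_j$. A \emph{cell} is a set $\phi(\Z_p^n)$, with $\phi$
unitriangular over~$\Q_p$. It has volume one.

For a function $f$ on $\Q_v^i$, define a function on $\Q_v^{i-1}$ by
\[ \mathsf Nf(x')=\sum_{E\in\Q_p/\Z_p}\sup_{y\in E}|f(x',y)|
\quad\text{or}\quad
\mathsf Nf(x')=\sup_{y\in\R}\sum_{k\in\Z}|f(x',y+k)|, \]
according as $v=p$ or $v=\infty$. For $f$ on $\Q_v^n$ put $\norm f=\mathsf N^nf$.
This norm is monotone and dominates $\sup|f|$. By induction on~$n$, it is
invariant under unitriangular maps. In particular, the indicator function of a
cell has norm one. For $f=\bigotimes f_v$ we put $\norm f=\prod\norm{f_v}$. The
\emph{marginals} of $f$ are the functions
$f^{(i)}(x_1,\dots,x_i)=\int f\,dx_{i+1}\cdots dx_n$.

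\begin{lemm}\label{lemm.norm}
\textup{a)} If $f=\bigotimes f_v$, with $f_p=\one_{\Z_p^n}$ for almost all~$p$,
then $\sum_{x\in\Q^n}|f(x)|\le\norm f$.

\textup{b)} Let $f\ge0$ on $\Q_p^n$. If each $f^{(i)}$ is invariant under
translation of $x_i$ by $p^k\Z_p$, where $k\ge0$, then $\norm f\le p^{kn}\int f$.

\textup{c)} Let $f\ge0$ on $\R^n$. If each $f^{(i)}$ changes by a factor at most
$K$ when $x_i$ moves by at most~$1$, then $\norm f\le K^n\int f$.
\end{lemm}
\begin{proof}
The rational numbers lying in a given coset of $\Z_p$ for every $p$ (almost all
cosets being trivial) form one coset of~$\Z$. Summing over $x_n$, then
$x_{n-1}$, and so on, gives~a). In b) we have
$\mathsf Nf^{(i)}\le p^kf^{(i-1)}$, and in c) we have
$\mathsf Nf^{(i)}\le Kf^{(i-1)}$.
\end{proof}

\begin{lemm}\label{lemm.flow}
For $v\in S$ and real $\bs$ with all $u_\alpha>0$, the norm
$\norm{H_v(\cdot;\bs)^{-1}}$ is finite. For $p\notin S$ and all $m$, one has
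$\norm{\one_{\Sigma_m}}\le p^n\vol\Sigma_m$.
\end{lemm}
\begin{proof}
Since $\theta_i$ is tangent to $D$, the logarithmic derivatives along $\theta_i$
of a local equation of $D_\alpha$, and of the form $dx_1\wedge\dots\wedge dx_n$,
are regular. The flow of $\theta_i$ at time $g$ fixes $x_1,\dots,x_{i-1}$ and
adds $g$ to~$x_i$. Its Jacobian along the fibres of $(x_1,\dots,x_i)$ is
therefore its total Jacobian.

For $v=\infty$, glue the $\theta_i$ by a partition of unity on the compact
manifold $X(\R)$. For $|g|\le1$ the resulting flow changes heights and volumes
by bounded factors, so Lemma~\ref{lemm.norm}\,c) applies.

For $v=p$, divide $X(\Q_p)$ into finitely many balls, on each of which a field
$\theta_i$ is defined. For $g\in p^k\Z_p$ with $k$ large, $\exp(g\theta_i)$
preserves the balls, the heights and~$dx$. So Lemma~\ref{lemm.norm}\,b) applies.
If $p\notin S$, we may take the residue discs and $k=1$, since the exponential
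series converges on~$p\Z_p$.

Finally, $H_v(\cdot;\bs)^{-1}$ is integrable when all $u_\alpha>0$, as one sees
in coordinates adapted to~$D$.
\end{proof}

\section{Nonarchimedean computations}\label{sec.cells}

In Sections \ref{sec.cells} to~\ref{sec.sum}, $X$ is triangular. Put
$j_0=4n+4$ and $e=C_0j_0$, with $C_0$ and $\mathcal M$ as in
Lemma~\ref{lemm.T}.

\begin{lemm}\label{lemm.stable}
If $\phi$ has coefficients in $p^{-e}\Z_p$, the cell $\phi(\Z_p^n)$ is stable
under translation by $p^{ne}\Z_p^n$.
\end{lemm}
\begin{proof}
Solve $\phi(g')=\phi(g)+h$ one coordinate at a time. By induction,
$g'_j-g_j\in p^{(n-j+1)e}\Z_p$.
\end{proof}

Fix $N\ge ne$ such that the $\Sigma_m$ with $|m|\le j_0$ are stable under
$p^N\Z_p^n$, and put $k=N+2e$. For a stratum $W$, let $W_k$ be the
neighbourhood defined by the $k$-th power of its ideal. Set
$T(g)=T_n(g_n)\circ\dots\circ T_1(g_1)$. Since the actions preserve $D$, they
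lift to $\mathcal M$, fixing the section~$1$. Definition~\ref{defi} gives
identities of sections of $\mathcal M$ on $\Aff^n\times W_k$:
\begin{equation}\label{eq.spray}
x_j\circ T(g)=g_j+P_j,\qquad P_j\in H^0(W_k,\mathcal M)[g_1,\dots,g_{j-1}].
\end{equation}
These are finitely many algebraic data, and we spread them out away from~$S$.

Let $p\notin S$ and $1\le|m|\le j_0$, and let $x\in\Sigma_m$ reduce into~$W$.
Its class $\bar x\in X(\Z/p^k)$ is a point of~$W_k$. The section $1$ of
$\mathcal M$ has valuation at most $e$ at~$x$. Evaluate the coefficients of
$P_j$ at $\bar x$ and divide by the value of that section. We obtain elements of
$p^{-e}\Z_p/p^N\Z_p$ which depend only on~$\bar x$. Lift them to a unitriangular
map~$\phi_x$. By Lemma~\ref{lemm.stable}, its cell does not depend on the lifts.

\begin{prop}\label{prop.tile}
For $p\notin S$ and $1\le|m|\le j_0$,
\[ \one_{\Sigma_m}=\int_{\Sigma_m}\one_{\phi_x(\Z_p^n)}\,dx. \]
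In particular, $\norm{\one_{\Sigma_m}}\le\vol\Sigma_m$.
\end{prop}
\begin{proof}
Fix $g\in\Z_p^n$. The automorphism $T(g)$ permutes the classes modulo $p^k$
which lie in $\Sigma_m$ over~$W$, and all of them have volume
$p^{m\cdot\rho-kn}$. By \eqref{eq.spray}, each point in the class $T(g)\bar x$
has affine coordinates congruent to $\phi_x(g)$ modulo $p^{k-2e}=p^N$. So the
maps $x\mapsto\phi_x(g)$ and $x\mapsto x$ send the measure $dx$ on $\Sigma_m$ to
the same measure on $(\Q_p/p^N\Z_p)^n$.

Now integrate over~$g$. As $\phi_x$ preserves volume, the two sides of the
asserted identity have the same integral over every coset of $p^N\Z_p^n$. Both
are constant on these cosets.
\end{proof}

For transverse contacts we need an algebraic family of cells. Choose a smooth
affine dense open subset $Y_\alpha=\Spec R_\alpha$ of $D_\alpha$ which lies in
one stratum and avoids the other components, and near which $D_\alpha$ has an
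equation~$t$. By smoothness, the completion along $Y_\alpha$ is isomorphic to
$\Spf R_\alpha[[t]]$. Truncating the coefficients in \eqref{eq.spray} gives a
unitriangular map $\phi_\alpha$ over $R_\alpha[t,t^{-1}]$.

Give the variables rapidly increasing weights. The unitriangular maps in which
each $P_j$ has weighted degree at most that of $g_j$ form a unipotent algebraic
group $G$ over~$\Q$. We choose the weights so that $G$ contains all the
$\phi_\alpha$, and write $\mathfrak g$ for its Lie algebra. Separate negative
from nonnegative powers of $t$, successively along a central series of~$G$. This
gives a factorization
\begin{equation}\label{eq.loop}
\phi_\alpha=\psi_\alpha(t^{-1})\,\kappa_\alpha,\qquad
\psi_\alpha(\tau)=\exp\sum_{j=1}^{\ell}c_{\alpha,j}\tau^j,
\end{equation}
with $\kappa_\alpha\in G(R_\alpha[t])$ and
$c_{\alpha,j}\in\mathfrak g\otimes R_\alpha$. Spread it out as well. For
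$p\notin S$ with $r_\alpha(p)>0$, define
\[ \mu_{\alpha,p}=\int_{Y_\alpha(\Z_p)}\int_{\Z_p}
\one_{\psi_\alpha(y,w/p)(\Z_p^n)}\,dw\,dy, \]
using the canonical probability measures. Put $\mu_{\alpha,p}=0$ if
$r_\alpha(p)=0$.

\begin{coro}\label{coro.mu}
One has
$\norm{p^{1-\rho_\alpha}\one_{\Sigma_\alpha}-r_\alpha(p)\mu_{\alpha,p}}
\ll p^{-1/2}$.
\end{coro}
\begin{proof}
Apply Proposition~\ref{prop.tile}. The points of $\Sigma_\alpha$ not reducing
into $Y_\alpha$ have volume $O(p^{\rho_\alpha-2})$. The remaining classes are
uniformly parametrized by $y\in Y_\alpha(\Z_p)$ and $t=p/w$, with
$w\in\Z_p^\times$. Their cells are $\psi_\alpha(y,w/p)(\Z_p^n)$, because
$\kappa_\alpha(y,t)$ preserves~$\Z_p^n$. Allowing $w\in p\Z_p$ changes the
average by $O(1/p)$ in norm. We conclude by~\eqref{eq.vol}.
\end{proof}

\section{Equidistribution of cells}\label{sec.equi}

Consider functions $f=f_\infty\otimes f_\fin=\bigotimes f_v$, each given with a
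positive integer $d$ divisible by the primes of~$S$. We say that $f$ has
\emph{level at most~$M$} if:
\begin{itemize}
\item $d\le M$, and $f_p=\one_{\Z_p^n}$ for $p\nmid d$;
\item $f_\fin$ is supported in $d^{-1}\hat\Z^n$, invariant under $d\hat\Z^n$,
and bounded by~$M$;
\item $f_\infty$ is supported in $|x|\le M$, and its supremum and Lipschitz
constant are at most~$M$.
\end{itemize}
A family $q_J=(q_\alpha)_{\alpha\in J}$, with $J\subset\cA$, is
\emph{admissible} if its members are squarefree positive integers, prime to each
other and to~$d$, with
$r_\alpha(q_\alpha):=\prod_{p\mid q_\alpha}r_\alpha(p)\neq0$. Let $f[q_J]$ be
obtained by replacing $f_p$ with $\mu_{\alpha,p}$ for $p\mid q_\alpha$. It has
level at most $M\prod q_\alpha^C$, norm at most $\norm f$, and the same integral
as~$f$.

For $I\subset\cA$, let $\mathfrak g_I\subset\mathfrak g$ be the smallest Lie
subalgebra over $\Q$ such that $c_{\alpha,j}\in\mathfrak g_I\otimes R_\alpha$
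for all $\alpha\in I$ and all~$j$. Let $G_I$ be the corresponding subgroup. Put
\[ A_I(f)=\int_{G_I(\Q)\backslash G_I(\A_\Q)}\
\sum_{x\in\Q^n}f(h^{-1}x)\,dh, \]
where $dh$ has mass one. Thus $A_\emptyset(f)=\sum_xf(x)$, and
$|A_I(f)|\le\norm f$ by Lemma~\ref{lemm.norm}.

We use the quantitative form of Leibman's theorem due to Green and Tao. The
statement below is \cite[Thm.~1.16]{GT}, with the length of the orbit tending to
infinity and the lower central series with each term repeated $\ell$ times as
filtration.

\begin{theo}[Green--Tao]\label{theo.GT}
Fix a unipotent $\Q$-group $U$, a lattice $\Lambda\subset U(\Q)$ of $U(\R)$, and
$\ell\ge1$. Let $\gamma(w)=\exp\sum_{j=1}^\ell C_jw^j$ with rational~$C_j$, and
let $0<\eps<1/2$. Suppose that, for some Lipschitz function $\Theta$ on
$U(\R)/\Lambda$, the mean of the periodic sequence $\Theta(\gamma(w))$, $w\in\Z$,
differs from $\int\Theta$ by more than $\eps\norm\Theta_{\mathrm{Lip}}$.

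Then there is a nonzero continuous homomorphism $\eta\colon U(\R)\to\R$, with
$\eta(\Lambda)\subset\Z$ and $|\eta|\le\eps^{-C}$, such that
$\eta(\gamma(w))\in\Z$ for all $w\in\N$. The constant $C$ does not depend on
$\gamma$, $\Theta$ or~$\eps$.
\end{theo}

\begin{prop}\label{prop.equi}
Let $I,J\subset\cA$ be disjoint, with $J\ne\emptyset$. If $f$ has level at most
$M$, $q_J$ is admissible and $Q=\min_{\alpha\in J}q_\alpha$, then
\[ A_I(f[q_J])=A_{I\cup J}(f)+O(M^CQ^{-c}). \]
\end{prop}
\begin{proof}
In Steps 1 to 3 we assume that $I=\emptyset$.

\emph{Step 1. A polynomial orbit.}
Let $K\subset G_J(\A_\fin)$ consist of the maps with coefficients in $\hat\Z$
which are congruent to the identity modulo~$d^C$. For $C$ large, $K$ fixes
$f_\fin$. Put $\Gamma=G_J(\Q)\cap K$ and
\[ \Theta(h)=\sum_{x\in\Q^n}f_\infty(hx)f_\fin(x),\qquad h\in G_J(\R)/\Gamma. \]
By strong approximation, $\Theta$ has mean $A_J(f)$.

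Fix $y=(y_p)$, with $y_p\in Y_\alpha(\Z_p)$ for $p\mid q_\alpha$. For
$w\in\hat\Z$, let $h(y,w)\in G_J(\A_\fin)$ have components
$\psi_\alpha(y_p,w/p)$ at these primes, and $1$ elsewhere. Choose
$C_j\in\mathfrak g_J$ very close to the finite adele with components
$p^{-j}c_{\alpha,j}(y_p)$ at these primes and $0$ elsewhere. As $\hat\Z$ is
compact, we can ensure that $\gamma(w)=\exp\sum C_jw^j$ lies in $h(y,w)K$ for
all $w\in\Z$. Then
\[ \sum_{x\in\Q^n}f_\infty(x)f_\fin\big(h(y,w)^{-1}x\big)=\Theta(\gamma(w)). \]
Since $\Z$ is equidistributed in $\hat\Z$, the number $A_\emptyset(f[q_J])$ is
the average over $y$ of the mean of $\Theta(\gamma(w))$.

\emph{Step 2. A fixed nilmanifold.}
Let $\xi_1,\dots,\xi_l$ lift a basis of
$\mathfrak g_J/[\mathfrak g_J,\mathfrak g_J]$. Let $U$ be the free unipotent
group on $l$ generators, of the same class as~$G_J$, and $\Lambda$ the lattice
which they generate. For a fixed power $d'$ of~$d$, the elements $\exp(d'\xi_i)$
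lie in~$\Gamma$. Sending the generators to them defines a surjection $U\to G_J$
which is an isomorphism on abelianizations.

The pull-back of $\Theta$ to $U(\R)/\Lambda$ has the same mean. Its Lipschitz
norm is $O(M^C)$, because over a fixed compact subset of $U(\R)$ the
coefficients of $h$, and the number and size of the contributing~$x$, are all
$O(M^C)$.

Lift the $C_j$ and apply Theorem~\ref{theo.GT}. The mean of $\Theta(\gamma(w))$
is $A_J(f)+O(\eps M^C)$, unless there is $\eta\in\Z^l$ with
$0<|\eta|\le\eps^{-C}$ such that $\sum_j\eta(C_j)w^j$ takes its values in
$d'\Z$. Here $\eta$ is viewed as the character of $\mathfrak g_J$ with
$\eta(\xi_i)=\eta_i$. In that case $\ell!\,\eta(C_j)\in\Z$. We may assume that
$S$ contains the primes up to $\ell$. The choice of $C_j$ then gives
\begin{equation}\label{eq.bad}
\eta(c_{\alpha,j})(y_p)\equiv0\pmod p\qquad
(\alpha\in J,\ p\mid q_\alpha,\ 1\le j\le\ell).
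\end{equation}

\emph{Step 3. The exceptional $y$.}
Fix $\eta\ne0$. By the minimality of $\mathfrak g_J$, one of the functions
$\eta(c_{\alpha,j})\in R_\alpha$ is nonzero. It lies in a finite-dimensional
$F_\alpha$-vector space independent of~$\eta$. A fixed basis of this space
remains independent modulo all primes outside~$S$. One of the coordinates of
$\eta(c_{\alpha,j})$ is nonzero, and its norm has a numerator $\nu\ll|\eta|^C$.

The variety $Y_\alpha$ is geometrically integral over~$F_\alpha$. So, for
$p\nmid\nu$, our function vanishes identically on none of the $r_\alpha(p)$
components which carry $\F_p$-points. By the Lang--Weil estimate, it vanishes at
$y_p$ modulo $p$ with probability $O(1/p)$. After enlarging~$S$, independently
of~$\eta$, this is at most $p^{-1/2}$. The $y_p$ are independent, so
\eqref{eq.bad} has probability $\ll|\eta|^Cq_\alpha^{-1/2}$.

Summing over $\eta$, the total error is $O(M^C(\eps+\eps^{-C}Q^{-1/2}))$. We
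take $\eps=Q^{-c}/3$ with $c$ small.

\emph{Step 4. Arbitrary $I$.}
For $\alpha\in I$, let $q_\alpha$ be distinct primes, split in $F_\alpha$, which
tend to infinity. By the case just proved, $A_\emptyset(f[q_{I\cup J}])$ tends
to $A_I(f[q_J])$. By the same case, it stays within $O(M^CQ^{-c})$ of
$A_{I\cup J}(f)$.
\end{proof}

\section{Summation over the denominators}\label{sec.sum}

Let $q=(q_\alpha)_{\alpha\in\cA}$ be admissible for~$f$. Write $I^c$ for the
complement of $I$ in~$\cA$, and put
\[ a_J=A_J(f[q_{J^c}]),\qquad
\Delta_I(f,q)=\sum_{J\supset I}(-1)^{\#(J\setminus I)}a_J. \]
Then $\Delta_I$ does not depend on $q_I$, and M\"obius inversion gives
\begin{equation}\label{eq.moebius}
\sum_{I\supset J}\Delta_I(f,q)=a_J.
\end{equation}
Proposition~\ref{prop.equi} saves a power of the smallest denominator. In
$\Delta_I$ we can save a power of the largest.

\begin{lemm}\label{lemm.delta}
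Let $f$ have level at most $M$, and let $Q=\max_{\alpha\notin I}q_\alpha$, with
$Q=1$ if $I=\cA$. For $0\le\kappa\le1$,
\[ \Delta_I(f,q)\ll\norm f^{1-\kappa}M^{C\kappa}Q^{-c\kappa}. \]
\end{lemm}
\begin{proof}
As $\Delta_I\ll\norm f\ll M^C$, it suffices to treat $\kappa=1$ and $Q>1$. Let
$r=\#\cA$ and fix a small $\vartheta>0$. One of the intervals
$[Q^{\vartheta^{i+1}},Q^{\vartheta^i})$, with $0\le i<r$, contains no $q_\alpha$
with $\alpha\notin I$. Let $E$ be the nonempty set of $\alpha\notin I$ such that
$q_\alpha\ge Q^{\vartheta^i}$.

For $J\supset I$, apply Proposition~\ref{prop.equi} to the function
$f[q_{(J\cup E)^c}]$ and the family $q_{E\setminus J}$. If $\vartheta$ is small
enough, it gives
\[ a_J-a_{J\cup E}\ll M^CQ^{C\vartheta^{i+1}-c\vartheta^i}
\ll M^CQ^{-c\vartheta^r/2}. \]
The alternating sum of the $a_{J\cup E}$ is zero, since its terms cancel in
pairs.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.key}]
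Let $\Re(u_\alpha)\ge3/4$ for all~$\alpha$. Implied constants may depend on an
upper bound for $\Re(\bs)$, but exponents will not.

\emph{Decomposition of the height.}
For $p\notin S$, write
\[ H_p(\cdot;\bs)^{-1}=\sum_\alpha r_\alpha(p)p^{-u_\alpha}\mu_{\alpha,p}
+\sum_{j\ge0}f_{p,j}, \]
where $f_{p,j}=\sum_{|m|=j}p^{-m\cdot\bs}\one_{\Sigma_m}$ for $j\ne1$, and
\[ f_{p,1}=\sum_\alpha p^{-u_\alpha}
\big(p^{1-\rho_\alpha}\one_{\Sigma_\alpha}-r_\alpha(p)\mu_{\alpha,p}\big). \]
We have $\norm{f_{p,j}}\ll p^{-1-j/4}$ for $j\ge1$. For $j=1$ this is
Corollary~\ref{coro.mu}. For $j\ge2$ it follows from \eqref{eq.vol}, together
with Proposition~\ref{prop.tile} if $j\le j_0$ and Lemma~\ref{lemm.flow} if
$j>j_0$.

For $v\in S$, write $H_v(\cdot;\bs)^{-1}=\sum_{j\ge1}f_{v,j}$. At a prime $p$ we
restrict to the sets $\langle x\rangle=p^{j-1}$. At infinity we use a smooth
partition of unity with supports in $\langle x\rangle\asymp2^j$. By
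\eqref{eq.size}, and Lemma~\ref{lemm.flow} with all $u_\alpha=1/2$, we have
$\norm{f_{v,j}}\ll2^{-cj}$.

For $\bj=(j_v)$ with finite support, put $f_\bj=\bigotimes f_{v,j_v}$ and
$N(\bj)=2^{j_\infty}\prod p^{j_p}$. By \eqref{eq.size}, the remarks following
it, and Lemma~\ref{lemm.stable}, $f_\bj$ has level $\ll(1+|\bs|)N(\bj)^C$. Its
integer $d$ is composed of the primes with $j_p\ge1$. The bounds above show
that, for any fixed $C$ and all sufficiently small $\kappa\ge0$, the series
\begin{equation}\label{eq.conv}
\sum_\bj\norm{f_\bj}^{1-\kappa}N(\bj)^{C\kappa}
\end{equation}
converges uniformly in~$\bs$.

\emph{Proof of \textup{a)}.}
Expand the product of the local heights. For $\Re(u_\alpha)>1$, we obtain
\[ Z(\bs)=\sum_\bj\ \sum_{q\text{ admissible}}A_\emptyset(f_\bj[q])
\prod_\alpha\frac{r_\alpha(q_\alpha)}{q_\alpha^{u_\alpha}}. \]
Everything converges absolutely, by Lemma~\ref{lemm.norm}\,a)
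and~\eqref{eq.conv}. Insert \eqref{eq.moebius} with $J=\emptyset$. In the term
indexed by~$I$, sum first over~$q_I$. With
$d_1=\prod p^{j_p}\prod_{\alpha\notin I}q_\alpha$, this sum equals
\[ \prod_{p\nmid d_1}\Big(1+\sum_{\alpha\in I}r_\alpha(p)p^{-u_\alpha}\Big)
=E_{I,d_1}(\bs)\prod_{\alpha\in I}\zeta_{F_\alpha}(u_\alpha). \]
The Euler product $E_{I,d_1}$ is holomorphic and $O_\eps(d_1^\eps)$ for
$\Re(u_\alpha)\ge3/4$. We get the desired formula, with
\[ \Phi_I(\bs)=\sum_{\bj,\,q_{I^c}}\Delta_I(f_\bj,q)\,E_{I,d_1}(\bs)
\prod_{\alpha\notin I}\frac{r_\alpha(q_\alpha)}{q_\alpha^{u_\alpha}}. \]
Each term is holomorphic. Apply Lemma~\ref{lemm.delta} with a small $\kappa>0$,
and use $Q\ge\prod_{\alpha\notin I}q_\alpha^{1/r}$ and
$r_\alpha(q)\ll_\eps q^\eps$. By \eqref{eq.conv}, the series converges locally
uniformly for $\Re(u_\alpha)>1-\delta$, where $\delta=\min(1/4,c\kappa/2r)$. Its
sum is $O((1+|\bs|)^{C\kappa})$.

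\emph{Proof of \textup{b)}.}
We first show that $G_\cB$ is transitive on~$\Aff^n$. Orbits of unipotent groups
on affine varieties are closed, so otherwise there is no dense orbit.
Rosenlicht's theorem then gives a nonconstant invariant rational function. Its
numerator and denominator are invariant, since $G_\cB$ has no nontrivial
multiplicative character. So there is a nonconstant invariant polynomial~$P$.

Let $\alpha\in\cB$. The tautological point $x\in R_\alpha((t))^n$ is congruent
to $\phi_\alpha(0)$ modulo~$t^N$. By the argument of Lemma~\ref{lemm.stable} and
by \eqref{eq.loop}, it lies in
$\phi_\alpha(R_\alpha[[t]]^n)=\psi_\alpha(t^{-1})(R_\alpha[[t]]^n)$. Since
$\psi_\alpha$ fixes~$P$, we get $P(x)\in R_\alpha[[t]]$. So $P$ has no pole
along any $D_\alpha$ with $\alpha\in\cB$, a contradiction.

The orbit map of a unipotent group has a section, so $G_\cB(\A_\Q)$ is
transitive on~$\A_\Q^n$. The functional $A_\cB$ is an invariant Radon measure,
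hence a multiple of~$dx$. Every unitriangular image of $[0,1)^n\times\hat\Z^n$
contains exactly one rational point, as one sees coordinate by coordinate. Thus
$A_\cB(f)=\int f$. By \eqref{eq.moebius} with $J=\cB$, the terms with
$I\supset\cB$ add up to the expansion of $\hat H(\bs)$.

\emph{Proof of \textup{c)}.}
Keep only the $x\in[0,1)^n$ which are integral at the primes of $S$ and lie in
$\Sigma_{m_p}$, with $|m_p|\le1$, at the others. By
Proposition~\ref{prop.tile} and the observation just made, there are exactly
$\prod_p\vol\Sigma_{m_p}$ such points for given $(m_p)$. Hence
\[ Z(\bs)\gg\prod_{p\notin S}
\Big(1+\sum_\alpha p^{-s_\alpha}\vol\Sigma_\alpha\Big)
\gg\prod_\alpha\zeta_{F_\alpha}(u_\alpha), \]
by~\eqref{eq.vol}.
\end{proof}

\section{The infinitesimal case}

It remains to prove parts b) and c) of Theorem~\ref{theo.inf}. Condition (T)
passes to the Weil restriction: it can be checked over $\bar\Q$, with the fields
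$\sum_\sigma\sigma(e_l)\theta_i^\sigma$. So we still assume that $F=\Q$. The
next lemma replaces Proposition~\ref{prop.tile}.

\begin{lemm}\label{lemm.marg}
Assume \textup{(T)} and fix $m$. For all large $p$, each marginal
$\one_{\Sigma_m}^{(i)}$ is invariant under translation of $x_i$ by~$\Z_p$.
\end{lemm}
\begin{proof}
The set $\Sigma_m$ also makes sense over fields of Laurent series in~$t$, with
ring of integers~$\mathfrak o$. It lies in $t^{-e}\mathfrak o^n$ and is stable
under $t^N\mathfrak o^n$, for some $e,N$ depending only on~$m$. The assertion is
thus an identity between the volumes of the definable sets
$\{x\in\Sigma_m\,;\,\operatorname{ord}(x_j-c_j)\ge N\text{ for }j\le i\}$. By
the transfer principle of Cluckers and Loeser \cite[\S9]{CL}, for large $p$ such
an identity holds for all parameters over $\Q_p$ if and only if it does over
$\F_p((t))$.

For $k$ large, let $J$ be the variety of $k$-jets in $X$ which have contact
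$m_\alpha$ with each~$D_\alpha$. The functions $x_1,\dots,x_i$ define a morphism
$\pi$ from $J$ to the affine space $E=(t^{-e}\mathfrak o/t^N\mathfrak o)^i$.
Over $\F_p((t))$ the marginal is a constant multiple of $\#\pi^{-1}(c)(\F_p)$.
We must show that this number is constant in each direction
$\epsilon=(0,\dots,0,t^l)$, for $0\le l<N$.

We argue as in Ehresmann's fibration theorem. The local fields $t^l\theta_i$
define vector fields on the jet space which are tangent to $J$ and project
to~$\epsilon$. Glue them by a partition of unity on $X(\C)$. The resulting field
and its multiple by $\sqrt{-1}$ are complete. Indeed, $X(\C)$ is compact, and
the differential equation is affine on the fibres of each step in the tower of
jet spaces. Their flows trivialize $\pi$ topologically in the
direction~$\C\epsilon$.

So the $\ell$-adic sheaves $R^j\pi_!\Q_\ell$ are pulled back from the quotient
of $E$ by this line. This says that an adjunction map between constructible
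sheaves is an isomorphism. It holds in characteristic zero, hence for large~$p$.
The Grothendieck--Lefschetz trace formula gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo.inf}\,\textup{b)}]
Enlarge $S$ so that Lemma~\ref{lemm.marg} holds for $|m|\le j_0$. For these $m$,
Lemma~\ref{lemm.norm} gives $\norm{\one_{\Sigma_m}}\le\vol\Sigma_m$. For the
others we use Lemma~\ref{lemm.flow}. Denote these upper bounds by $\beta_p(m)$,
and let $V(B)$ be the sum of $\prod_p\beta_p(m_p)$ over all $(m_p)_{p\notin S}$
with $\prod p^{m_p\cdot\lambda}\le B$.

By \eqref{eq.vol}, the associated Dirichlet series is
$\prod_{\alpha\in\cB}\zeta_{F_\alpha}(1+\lambda_\alpha(s-a))$ times an Euler
product which converges absolutely to the left of $a$ and is positive at~$a$. So
$V(B)\asymp B^a(\log 2B)^{b-1}$ for $B\ge1$. The same holds if we impose
$|m_p|\le1$.

For $v\in S$, Lemma~\ref{lemm.flow} shows that the indicator function of
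$\{2^j\le H_v(\cdot;\lambda)<2^{j+1}\}$ has norm $\ll2^{j(a-\eps)}$, for some
$\eps>0$. This set is empty for $j<-C$. By Lemma~\ref{lemm.norm}\,a),
\[ N(\lambda,B)\ll\sum_{(j_v)_{v\in S}}2^{(a-\eps)\sum j_v}\,
V\big(2^{-\sum j_v}B\big)\ll B^a(\log B)^{b-1}. \]
For the lower bound, take the points used in the proof of
Proposition~\ref{prop.key}\,c). Sum successively over $x_n,\dots,x_1$ and apply
Lemma~\ref{lemm.marg}. Their number for given $(m_p)$ is again
$\prod\vol\Sigma_{m_p}$, and their height is $\ll\prod p^{m_p\cdot\lambda}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo.inf}\,\textup{c)}]
Let $X_0$ be the projective completion of $\mathcal O(4)$ over~$\P^2$, with
affine coordinates $(x,y,z)$. It is an equivariant compactification of~$\ga^3$.
Let $D_0$ be the divisor over the line at infinity. The closure $V$ of the
surface $z^2=y(x^7+y^7)$ meets $D_0$ transversally, along a smooth curve
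disjoint from the other boundary component. Blow up this curve. Then blow up,
three more times, the intersection of the last exceptional divisor with the
strict transform of~$V$. The result $X$ is smooth with snc boundary. Call its
exceptional divisors $E_1,\dots,E_4$.

Put $t=1/x$, $u=y/x$ and $w=z/x^4$. A dense open subset of $E_j$ is given by
$t=0$ in the chart
\[ w^2-u(1+u^7)=t^jv_j. \]
The anticanonical coefficient of $D_0$ is $7$, and that of $E_j$ is $7-j$.

The translations of $z$ lift to~$X$, since
$\partial v_j/\partial z=2wt^{4-j}$. Where $w\ne0$, the functions $(t,u,v_j)$
are \'etale coordinates. There we lift $\partial_x$ and $\partial_y$ from $\P^2$
by requiring that they kill~$v_j$. The lifts are $-t(t\partial_t+u\partial_u)$
and $t\partial_u$, and their exponentials converge $t$-adically. This gives the
three actions along a dense open subset of each~$E_j$. Along the two other
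components we use the translations of~$X_0$.

Take $\lambda_\alpha=1$ on $E_4$ and $\lambda_\alpha=\rho_\alpha$ elsewhere, so
that $a=3$. For $q$ prime to $S$, consider the points
\[ (x_0/q,\ 0,\ z_0/q^2),\qquad 0\le x_0<q,\quad(x_0,q)=1,\quad0\le z_0<q^2. \]
At a prime $p\mid q$ they satisfy $|t|_p=|q|_p$, $u=0$ and $|w|_p\le|t|_p^2$. So
they are integral points of the chart with $j=4$, and their local height is
$|q|_p^{-1}$. They are integral at all other primes and bounded at infinity.
Hence their height is $\ll q$, and
\[ N(\lambda,B)\gg\sum_{q\le cB}\varphi(q)\,q^2\gg B^4, \]
where $q$ is prime to $S$ and $\varphi$ is Euler's function.
\end{proof}

\end{document}
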